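\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Lower Ricci Curvature, the Geodesic Equation,\\ and\\ Quantum Ergodicity of Noncollapsed Limit Spaces}
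\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider compact Gromov-Hausdorff limits $Y$ of $n$-manifolds with lower bounds on Ricci curvature and volume, and more generally compact noncollapsed RCD spaces without boundary. The singular points of $Y$ may be dense, and Colding and Naber showed that even geodesics leaving a regular point need not make definite angles. We prove that geometric optics is nevertheless valid on $Y$. First we show that the geodesic equation is well posed in the sense of DiPerna and Lions: almost all of its solutions minimize locally and are determined by their initial conditions, and the Liouville equation has unique bounded solutions. We then prove an Egorov theorem, which says that on average high frequency waves travel along geodesics. It holds above a frequency that depends on the space only through its dimension and the bounds on Ricci curvature, volume and diameter, so it also gives a new estimate for smooth manifolds. Finally we extend the quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdi\`ere to all such spaces, including closed Alexandrov spaces, and to arbitrary bounded convex domains.
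\end{abstract}

\section{Introduction}

This paper concerns Gromov-Hausdorff limits
\begin{align}
(M^n_\alpha,g_\alpha)\stackrel{GH}{\rightarrow}(Y^n,d)
\end{align}
of closed manifolds of dimension $n\geq 2$ with
\begin{align}\label{con:Ricci}
\Ric(M_\alpha)\geq -(n-1)
\end{align}
and
\begin{align}\label{con:volume}
\Vol(M_\alpha)\geq v_0>0\, ,\qquad \operatorname{diam}(M_\alpha)\leq D\, .
\end{align}
We work in the larger class $\cM=\cM(n,v_0,D)$ of ${\rm RCD}(-(n-1),n)$ spaces whose measure is the Hausdorff measure $\Vol=\mathcal H^n$, which satisfy (\ref{con:volume}), and which have no boundary, meaning that no tangent cone is a half space. This class is Gromov-Hausdorff compact and volume is continuous on it, see \cite{ChC2}, \cite{DG}, \cite{BNS}. It contains the limits above, and by \cite{P} the closed Alexandrov spaces of curvature $\geq -1$ which satisfy (\ref{con:volume}).

How closely does such a space resemble a Riemannian manifold? Colding and Naber \cite{CN2} examined this for the best behaved limits, the uniform Reifenberg spaces. They embedded these in Euclidean space by bi-Lipschitz maps. They also found one whose metric is not H\"older continuous in any chart, and in which no two distinct geodesics leaving a certain point make a definite angle. They concluded that initial conditions cannot be expected to determine geodesics. Since then Honda \cite{Ho} has shown that angles exist away from cut loci, Deng \cite{De} has shown that minimizing geodesics never branch in their interior, and bi-Lipschitz charts at regular points have been announced in \cite{O}. On Alexandrov spaces a measure preserving flow of locally minimizing geodesics was obtained by Kapovitch, Lytchak and Petrunin \cite{KLP} together with Bru\`e, Mondino and Semola \cite{BMS}.

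These results on geodesics are about curves already known to minimize. On a smooth manifold it is the geodesic {\it equation} which ties geometry to analysis, since high frequency waves follow its solutions. Our purpose is to show that this tie survives under (\ref{con:Ricci}) and (\ref{con:volume}).

Let us first write the equation down. A space $Y\in\cM$ has a Euclidean tangent space $T_x$ at almost every point. Thus it has a measurable tangent bundle $TY$, and a unit sphere bundle $SY$ with a Liouville probability measure $\cL$. Let $\varphi_j$ be a real orthonormal basis of eigenfunctions, $-\Delta\varphi_j=\lambda_j^2\varphi_j$. They are Lipschitz and their Hessians lie in $L^2$. Off a null set the functions $\varphi_j(x)$ and $d\varphi_j(v)$ separate the points $(x,v)$ of $SY$, so we may use them as coordinates and view $SY$ as a Borel subset of $\RR^\NN$. The geodesic equation reads
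\begin{align}\label{e:geodesic}
\frac{d}{dt}\varphi_j(\sigma)=d\varphi_j(\dot\sigma)\, ,\qquad \frac{d}{dt}\,d\varphi_j(\dot\sigma)=\Hess\varphi_j(\dot\sigma,\dot\sigma)\, .
\end{align}
Its coefficients are only defined almost everywhere, so as in \cite{DL}, \cite{AT} one considers families of solutions which do not concentrate.

\begin{definition}
A solution of (\ref{e:geodesic}) is a curve $(\sigma,\dot\sigma)$ in $\RR^\NN$ with absolutely continuous coordinates, which for almost every $t$ lies in $SY$ and satisfies (\ref{e:geodesic}). A {\it regular family} on an interval $I$ is a finite measure $\pi$ on the solutions defined on $I$ such that, for some $L<\infty$, the distribution of $\dot\sigma(t)$ is at most $L\cL$ for every $t\in I$.
\end{definition}

For a polynomial $Q$ in the coordinates, define $\cX Q$ by the Leibniz rule from $\cX\varphi_j=d\varphi_j(v)$ and $\cX\, d\varphi_j(v)=\Hess\varphi_j(v,v)$. A uniformly bounded family of functions $\rho_t$ on $SY$ solves the {\it Liouville equation} if for all $Q$ and $t$
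\begin{align}\label{e:Liouville}
\int\rho_tQ\,d\cL=\int\rho_0Q\,d\cL+\int_0^t\!\int\rho_s\,\cX Q\,d\cL\,ds\, .
\end{align}
None of these notions depends on the choice of eigenbasis. Our first theorem says that both equations are well posed.

\begin{theorem}\label{t:wellposed}
Let $Y\in\cM$. There is a group $\Phi_t$ of $\cL$-preserving transformations of $SY$ with the following properties.
\begin{enumerate}
\item For almost every $v$ the curve $t\mapsto\Phi_tv$ solves (\ref{e:geodesic}) on $\RR$, and its projection $\gamma_v$ is a locally minimizing unit speed geodesic.
\item If $\pi$ is any regular family on an interval containing $0$, then $\sigma=\gamma_{\dot\sigma(0)}$ for $\pi$-almost every $\sigma$.
\item Every bounded solution of the Liouville equation is given by $\rho_t=\rho_0\circ\Phi_{-t}$.
\end{enumerate}
\end{theorem}

The point of the theorem lies in the last two statements, where no minimizing property is assumed. To our knowledge they are new for Alexandrov spaces as well. They do not follow from \cite{DL} or \cite{AT}, which require an integrable derivative of the vector field. Here that would be a derivative of the Christoffel symbols, while we have only a one-sided bound on a trace of the curvature.

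We now come to the main result. Regard a function $a$ on $Y$ as a multiplication operator, and let
\begin{align}
a(t)\equiv e^{it\sqrt{-\Delta}}\,a\,e^{-it\sqrt{-\Delta}}
\end{align}
be its evolution under the wave group. Let $N(\lambda)=\#\{j:\lambda_j\leq\lambda\}$.

\begin{theorem}\label{t:Egorov}
For every $k\in\NN$ and $T,\epsilon>0$ there is $\bar\lambda(n,v_0,D,k,T,\epsilon)$ such that the following holds. If $Y\in\cM$, if $a_1,\ldots,a_k:Y\to[0,1]$ are $1$-Lipschitz, if $|t_1|,\ldots,|t_k|\leq T$ and if $\lambda\geq\bar\lambda$, then
\begin{align}\label{e:Egorov}
\Bigg|\frac{1}{N(\lambda)}\sum_{\lambda_j\leq\lambda}\big\langle a_1(t_1)\cdots a_k(t_k)\varphi_j,\varphi_j\big\rangle-\int_{SY}\prod_{m=1}^k a_m(\gamma_v(t_m))\,d\cL(v)\Bigg|<\epsilon\, .
\end{align}
\end{theorem}

On one fixed smooth manifold this follows from the classical theorem of Egorov, with a threshold depending on derivatives of the metric. In Theorem \ref{t:Egorov} the wavelength $\lambda^{-1}$ may be far larger than the injectivity radius and the curvature scale. The volume bound cannot be dropped. Indeed, on a flat torus collapsing to a circle the waves below any fixed frequency are eventually those of the circle and go around it at unit speed, which typical geodesics do not. Our $\bar\lambda$ comes from compactness and is not effective.

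The case $k=1$ is a local Weyl law, compare \cite{AHT}, and says that eigenfunctions are equidistributed on average. The case $k=2$ gives information about individual eigenfunctions.

\begin{theorem}\label{t:QE}
Let $Y\in\cM$ and suppose that $\Phi_t$ is ergodic.
\begin{enumerate}
\item Every orthonormal eigenbasis has a subsequence of density one along which $|\varphi_j|^2\Vol$ converges weakly to $\Vol/\Vol(Y)$.
\item Let $Y_\alpha\to Y$ in $\cM$, let $a_\alpha\to a$ be continuous functions converging uniformly, and let $\bar a$ be the mean of $a$. Then for any eigenbases of the $Y_\alpha$ and any $\Lambda_\alpha\to\infty$,
\begin{align}\label{e:variance}
\frac{1}{N_\alpha(\Lambda_\alpha)}\sum_{\lambda^\alpha_j\leq\Lambda_\alpha}\Big|\int_{Y_\alpha}a_\alpha|\varphi^\alpha_j|^2-\bar a\Big|^2\to 0\, .
\end{align}
\end{enumerate}
\end{theorem}

For smooth $Y$ the first statement is the quantum ergodicity theorem of \cite{Sh}, \cite{Z}, \cite{CdV}. In the second statement the flows of the $Y_\alpha$ need not be ergodic.

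The double of a bounded convex domain $\Omega\subseteq\RR^n$ is a closed Alexandrov space. The quotient of its flow by the reflection is the billiard flow of $\Omega$. We obtain the following, which was proved for convex domains with $C^{1,1}$ boundary in \cite{GL} and for piecewise smooth domains in \cite{ZZ}.

\begin{corollary}\label{c:convex}
Let $\Omega\subseteq\RR^n$ be any bounded convex domain with ergodic billiard flow. Then every Dirichlet or Neumann eigenbasis has a subsequence of density one which equidistributes in $\Omega$.
\end{corollary}

Let us indicate where the ingredients come from. The main new estimate is Proposition \ref{p:minimizing}. It bounds the probability that a solution of (\ref{e:geodesic}) fails to minimize at scale $\ell$ by the average volume deficit of balls at that scale, with a linear dependence. The deficit is $o(\ell)$ by \cite{BMS}, and the idea of summing such a bound over $\ell^{-1}$ time steps is from \cite{KLP}. To prove the estimate we smooth distance functions by the heat flow, as Colding and Naber do in \cite{CN1}, and control Hessians by volume in the spirit of \cite{ChC1}. The plan of deducing a semiclassical limit from uniqueness of bounded solutions of the Liouville equation was used for rough potentials on $\RR^n$ in \cite{AFFGP} and \cite{FLP}.

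\section{Proof of Theorem 1.1}

Throughout the paper $C$ denotes a constant, which in this section depends only on $n,v_0,D$. We put $\kappa=n-1$ and write $\omega_n$ for the volume of the Euclidean unit ball. Besides the Bishop-Gromov inequality we use the following facts about $Y\in\cM$.

\begin{enumerate}
\item[(a)] By \cite{JLZ}, for $s\leq 1$ the heat kernel satisfies $p_s\geq C^{-1}s^{-n/2}e^{-d^2/3s}$ and $p_s+\sqrt s|\nabla p_s|\leq Cs^{-n/2}e^{-d^2/5s}$. Hence for small $s$ the heat flow of a nonnegative function or measure $u$ satisfies
\begin{align}\label{e:heat}
P_su\leq CP_{s'}u\ \text{ if }2s\leq s'\leq 20s\, ,\qquad |\nabla P_su|\leq Cs^{-1/2}P_{2s}u\, .
\end{align}
\item[(b)] For $u\in D(\Delta)$ we have $\|\Hess u\|_{2}\leq C(\|\Delta u\|_2+\|u\|_2)$ and ${\rm tr}\Hess u=\Delta u$. If moreover $u$ is Lipschitz and $\Delta u\in W^{1,2}$, then $|\nabla u|^2\in W^{1,2}$, its differential is $2\Hess u(\nabla u,\cdot)$, and weakly
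\begin{align}\label{e:Bochner}
\tfrac12\Delta|\nabla u|^2\geq|\Hess u|^2+\langle\nabla u,\nabla\Delta u\rangle-\kappa|\nabla u|^2\, .
\end{align}
See \cite{Sa}, \cite{G2}, \cite{Ha}, \cite{DG}.
\item[(c)] For almost every $x$ there is a Lipschitz map $u_x:Y\to T_x$ with $u_x(x)=0$, such that the maps $r^{-1}u_x$ realize the measured convergence of $(Y,r^{-1}d,r^{-n}\Vol,x)$ to $(T_x,\Leb)$ as $r\to0$. Every Lipschitz $f$ satisfies $f=f(x)+\langle\nabla f(x),u_x\rangle+o(d(x,\cdot))$ for almost every $x$. See \cite{Ch}, \cite{MN}, \cite{GP}, \cite{DG}.
\item[(d)] By the main theorem of \cite{BMS},
\begin{align}\label{e:BMS}
\int_Y\big|\omega_nr^n-\Vol(B_r(x))\big|\,dx=o(r^{n+1})\quad\text{as }r\to0\, .
\end{align}
\item[(e)] Minimizing geodesics do not branch \cite{De}. Consequently two locally minimizing unit speed geodesics on an interval which agree on a nontrivial subinterval coincide.
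\end{enumerate}

For $q\in Y$ let $f^q\equiv\frac12d(q,\cdot)^2$, and put $\log_xq\equiv-\nabla f^q(x)$, which is defined for almost every pair $(x,q)$. Our strategy is to show that a solution which is initially aimed at $q$ usually stays aimed at $q$. The first lemma will guarantee that most short vectors are aimed at something. We fix $0<\ell\leq\frac1{10}$.

\begin{lemma}\label{l:Bishop}
For almost every $x$, the image of $\Vol|_{B_\ell(x)}$ under $\log_x$ is at most $(1+C\ell^2)\Leb|_{B_\ell(0)}$.
\end{lemma}
\begin{proof}
By Fubini, for almost every $x$ the function $f^q$ is differentiable at $x$ with $|\nabla f^q(x)|=d(x,q)$ for almost every $q$. Let $\gamma_{x,q}:[0,1]\to Y$ be the minimizing geodesic from $x$ to $q$, which is unique for almost every $q$. Any limit $w$ of $r^{-1}u_x(\gamma_{x,q}(r))$ as $r\to0$ has $|w|=d(x,q)$ and $\langle\nabla f^q(x),w\rangle=-d(x,q)^2$, so $w=\log_xq$. By the measure contraction property, the image of $\Vol|_{B_\ell(x)}$ under $q\mapsto\gamma_{x,q}(r)$ is at most $(1+C\ell^2)r^{-n}\Vol|_{B_{r\ell}(x)}$. Apply $r^{-1}u_x$ and let $r\to0$.
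\end{proof}

All errors will be measured by
\begin{align}
\epsilon_q\equiv\big|\omega_n(10\ell)^n-\Vol(B_{10\ell}(q))\big|+\ell^{n+2}\, ,\qquad \cE\equiv\int_Y\epsilon_q\,dq\, .
\end{align}
By (\ref{e:BMS}) we have $\cE=o(\ell^{n+1})$.

Fix $q$ for the moment and write $f=f^q$, $B_r=B_r(q)$. The Laplacian comparison theorem \cite{G1} gives $\Delta f\leq 1+(n-1)d\coth d\leq n+\kappa f$, where $d=d(q,\cdot)$. Thus
\begin{align}
\mu\equiv(n+\kappa f)\Vol-\Delta f
\end{align}
is a nonnegative measure, of total mass at most $C$. Testing it with $\eta=\frac12(R^2-d^2)_+$, where $R=10\ell$, gives
$$
\int\eta\,d\mu\leq(n+2)\int_0^Rr\Vol(B_r)\,dr-R^2\Vol(B_R)+C\ell^{n+4}\leq C\ell^2\epsilon_q\, ,
$$
since $\Vol(B_r)\leq(1+Cr^2)\omega_nr^n$. Hence $\mu(B_{5\ell})\leq C\epsilon_q$.

We now smooth $f$ at a scale $\delta$, which is always assumed to be small in terms of $\ell,n,v_0,D$. Set
\begin{align}
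f_s\equiv P_sf\, ,\qquad \mu_s\equiv P_s\mu=n+\kappa f_s-\Delta f_s\, ,\qquad S_s\equiv\Hess f_s-g\, ,
\end{align}
where $g$ is the inner product on $TY$, and
\begin{align}\label{e:k}
k_s\equiv\int_0^s\mu_r\,dr=f-f_s+ns+\kappa\int_0^sf_r\,dr\geq0\, .
\end{align}
The Gaussian bounds and the gradient estimate $|\nabla f_s|\leq e^{\kappa s}P_s|\nabla f|$ give, for $0<s\leq12\delta^2$,
\begin{align}\label{e:local}
f_s\leq C\ell^2\ \text{ and }\ |\nabla f_s|\leq C\ell\ \text{ on }B_{4\ell}\, ,\qquad\int_{B_{4\ell}}\mu_s\leq C\epsilon_q\, .
\end{align}
The function $f$ solves $|\nabla f|^2=2f$. We record the failure of $f_s$ to do so by
\begin{align}\label{e:psi}
w_s\equiv2f_s-|\nabla f_s|^2\, ,\qquad\psi_s\equiv e^{-2\kappa s}w_s+(4\mu_s-2n)\int_0^se^{-2\kappa r}dr\, .
\end{align}
The next lemma says that $\psi_s$ is a nonnegative supersolution of the heat equation, and that it is small where $k_s$ is at most of order $\delta^2$. One should think of the remaining set as a neighborhood of the cut locus of $q$.

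\begin{lemma}\label{l:psi}
For $0<s<s'\leq12\delta^2$ we have $\psi_s\geq0$ and
\begin{align}\label{e:super}
\psi_{s'}\geq P_{s'-s}\psi_s+\int_s^{s'}P_{s'-r}|S_r|^2\,dr\, .
\end{align}
Further, for every $\Lambda\geq1$,
\begin{align}\label{e:psi_small}
\int_{B_{3\ell}\cap\{k_s<\Lambda\delta^2\}}\Big(\psi_s+|\nabla(f_s-f)|^2\Big)\leq C\Lambda\delta^2\epsilon_q\, .
\end{align}
\end{lemma}
\begin{proof}
Since ${\rm tr}\Hess f_s=\Delta f_s$, we have $|\Hess f_s|^2=|S_s|^2+n+2\kappa f_s-2\mu_s$. So (\ref{e:Bochner}) gives
$$
(\partial_s-\Delta)w_s\geq2|S_s|^2+2n-4\mu_s+2\kappa w_s\, ,
$$
and therefore $(\partial_s-\Delta)\psi_s\geq2e^{-2\kappa s}|S_s|^2\geq|S_s|^2$ weakly. Testing with nonnegative solutions of the backward heat equation gives (\ref{e:super}). As $s\to0$ we have $f_s\to f$ in $W^{1,2}$, so $\psi_s\to0$ in $L^1$. Thus (\ref{e:super}) also shows that $\psi$ is nonnegative.

From $|\nabla f|^2=2f$, (\ref{e:k}) and (\ref{e:local}) we get on $B_{4\ell}$ that
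\begin{align*}
w_s+|\nabla(f_s-f)|^2&=2(f_s-f)-2\langle\nabla f,\nabla(f_s-f)\rangle\\
&\leq2ns+2\langle\nabla f,\nabla k_s\rangle+Cs\ell^2\, .
\end{align*}
As $e^{2\kappa s}\int_0^se^{-2\kappa r}dr\geq s$, the term $2ns$ is absorbed when we pass to $\psi_s$, and
\begin{align}\label{e:psi_pointwise}
\psi_s+|\nabla(f_s-f)|^2\leq2\langle\nabla f,\nabla k_s\rangle+Cs(\mu_s+\ell^2)\, .
\end{align}
Let $\zeta$ be an $\ell^{-1}$-Lipschitz cutoff which is $1$ on $B_{3\ell}$ and vanishes outside $B_{4\ell}$, and let $\bar k=\min\{k_s,\Lambda\delta^2\}$. Using $\bar k\geq0$ and $-\Delta f\leq\mu$ we find
\begin{align*}
\int_{\{k_s<\Lambda\delta^2\}}\zeta\langle\nabla f,\nabla k_s\rangle&=-\int\zeta\bar k\,d\Delta f-\int\bar k\langle\nabla\zeta,\nabla f\rangle\\
&\leq\Lambda\delta^2\mu(B_{4\ell})+4\int_{B_{4\ell}}k_s\leq C\Lambda\delta^2\epsilon_q\, .
\end{align*}
Now multiply (\ref{e:psi_pointwise}) by $\zeta$ and integrate over $\{k_s<\Lambda\delta^2\}$.
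\end{proof}

Put $\tau=10\delta^2$. For $a\in[\delta^2,2\delta^2]$ define
\begin{align}
K&\equiv P_ak_\tau=k_{a+\tau}-k_a\, ,\\
b&\equiv|S_a|^2+\delta^{-1}|\nabla w_a|+\delta^{-2}\psi_a+\mu_{a+\tau}\, .
\end{align}
These nonnegative functions depend on $(q,a)$. We write $d\bar a=\delta^{-2}da$ for the uniform probability measure on $[\delta^2,2\delta^2]$. The function $b$ will bound the rate at which a solution can lose its aim.

\begin{lemma}\label{l:b}
For every $\Lambda\geq1$,
\begin{align}\label{e:b}
\int\!\int_{B_{2\ell}\cap\{K\leq\Lambda\delta^2\}}b\,dx\,d\bar a\leq C\Lambda\epsilon_q\, .
\end{align}
Further, for every $a$,
\begin{align}\label{e:bad_start}
\Vol\big(B_{2\ell}\cap\{K>\delta^2\text{ or }|\nabla(f_a-f)|>\delta\}\big)\leq C\epsilon_q\, .
\end{align}
\end{lemma}
\begin{proof}
By (\ref{e:local}) we have $\int_{B_{2\ell}}(K+k_a)\leq C\delta^2\epsilon_q$. So (\ref{e:bad_start}) follows from Chebyshev's inequality and (\ref{e:psi_small}) with $s=a$ and $\Lambda=1$.

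For (\ref{e:b}) we first claim that almost everywhere
\begin{align}\label{e:claim}
\int P_a\Big(|S_a|^2+\delta^{-1}|\nabla\psi_a|+\delta^{-2}\psi_a\Big)\,d\bar a\leq C\delta^{-2}\psi_\tau\, .
\end{align}
For the first and third terms, replace $P_a$ by $CP_{\tau-a}$ using (\ref{e:heat}) and apply (\ref{e:super}). For the second, let $s_j=2^{-j}\delta^2$ and write
$$
\psi_a=\sum_{j\geq1}P_{s_j}R_j\, ,\qquad R_1=\psi_{a-s_1}\, ,\qquad R_j=\psi_{a-s_j}-P_{s_j}\psi_{a-2s_j}\quad(j\geq2)\, .
$$
Each $R_j$ is nonnegative. The partial sums are $P_{s_j}\psi_{a-s_j}$, which are bounded in $W^{1,2}$ and tend to $\psi_a$ in $L^2$. Hence by (\ref{e:heat})
$$
P_a|\nabla\psi_a|\leq C\sum_js_j^{-1/2}P_{a+2s_j}R_j\leq C\sum_js_j^{-1/2}P_{\tau-a+s_j}R_j\, .
$$
The function $\Psi(s)=P_{\tau-s}\psi_s$ is nondecreasing in $s$ and lies between $0$ and $\psi_\tau$. For $j\geq2$ we have $P_{\tau-a+s_j}R_j=\Psi(a-s_j)-\Psi(a-2s_j)$, whose $d\bar a$-integral is at most $2^{-j}\psi_\tau$. For $j=1$ the corresponding term is at most $\psi_\tau$. Summing over $j$ proves (\ref{e:claim}).

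Now let $U=B_{3\ell}\cap\{k_\tau<4\Lambda\delta^2\}$. If $x\in B_{2\ell}$ and $K(x)\leq\Lambda\delta^2$, then $p_a(x,\cdot)$ gives mass at most $\frac14$ to $\{k_\tau\geq4\Lambda\delta^2\}$ and at most $\frac14$ to the complement of $B_{3\ell}$. So $P_a1_U(x)\geq\frac12$, and for every $u\geq0$
$$
\int_{B_{2\ell}\cap\{K\leq\Lambda\delta^2\}}u\leq2\int_UP_au\, .
$$
We apply this to the function in parentheses in (\ref{e:claim}), and then use (\ref{e:psi_small}) with $s=\tau$. Finally $|\nabla w_a|\leq2|\nabla\psi_a|+C\delta\mu_{2a}$ by (\ref{e:psi}) and (\ref{e:heat}), and the terms $\mu_{2a}$, $\mu_{a+\tau}$ are handled by (\ref{e:local}).
\end{proof}

Before turning to the main estimate let us note some properties of a regular family $\pi$. The $\varphi_j$ embed $Y$ as a compact subset of $\RR^\NN$, so each solution projects to a continuous curve $\sigma$ in $Y$. Expanding in eigenfunctions, and using (b) and the bound $L\cL$, we see that along almost every solution
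\begin{align}\label{e:chain}
\frac{d}{dt}u(\sigma)=du(\dot\sigma)\ \text{ for }u\in W^{1,2}\, ,\qquad\frac{d}{dt}du(\dot\sigma)=\Hess u(\dot\sigma,\dot\sigma)\ \text{ for }u\in D(\Delta)\, .
\end{align}
Here the differentiated quantities have absolutely continuous versions, with which they agree almost surely at each fixed time. Taking for $u$ the distances to a countable dense set shows that almost every $\sigma$ is $1$-Lipschitz.

\begin{proposition}\label{p:minimizing}
If $\pi$ is a regular family on $[0,\ell/4]$ with constant $L$, then
\begin{align}
\pi\big\{\sigma:d(\sigma(0),\sigma(\ell/8))<\ell/8\big\}\leq CL\,\ell^{-n}\cE\, .
\end{align}
\end{proposition}
\begin{proof}
It is convenient to vary the speed. Let $\tilde\pi$ be the image of $\pi\otimes c^{n-1}dc$, $c\in[\ell/4,\ell/2]$, under the map sending $(\sigma,c)$ to the curve $t\mapsto\sigma(ct)$, $t\in[0,\frac12]$. We denote the new curves by $\sigma$ as well. They satisfy (\ref{e:chain}) and $|\dot\sigma|\equiv c$, and at each time the distribution of $\dot\sigma(t)$ is at most $CL\,dx\,dv$ on $TY$. It suffices to prove
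\begin{align}\label{e:goal}
\tilde\pi\big\{d(\sigma(0),\sigma(\tfrac12))<c/2\big\}\leq CL\cE\, .
\end{align}

We say that $(q,a)$ is a {\it target} of $(x,v)\in TY$ if $d(x,q)<\ell$ and
\begin{align}\label{e:target}
K(x)\leq\delta^2\, ,\qquad|\nabla(f_a-f)|(x)\leq\delta\, ,\qquad|\log_xq-v|<\delta\, .
\end{align}
Sets of targets are measured by $dq\,d\bar a$.

\medskip
{\it Most vectors have many targets.} Restrict $dq\,d\bar a$ to the pairs with $d(x,q)<\ell$ which satisfy the first two conditions in (\ref{e:target}), and let $\nu_x$ be the image of this measure under $\log_x$. By Lemma \ref{l:Bishop} the measure $\beta_x=(1+C\ell^2)\Leb|_{B_\ell(0)}-\nu_x$ is nonnegative. Bishop-Gromov gives $\omega_n\ell^n-\Vol(B_\ell(x))\leq C\epsilon_x$. Together with (\ref{e:bad_start}) and Fubini this yields $\int\beta_x(T_x)\,dx\leq C\cE$.

The targets of $(x,v)$ have measure $\nu_x(B_\delta(v))$. If $|v|\leq\ell/2$ and this is less than $\frac12\omega_n\delta^n$, then $\beta_x(B_\delta(v))\geq\frac12\omega_n\delta^n$. The set of such $v$ has Lebesgue measure at most $2\beta_x(T_x)$. Thus, outside a set of curves of $\tilde\pi$-measure at most $CL\cE$, the targets of $\dot\sigma(0)$ have measure at least $\frac12\omega_n\delta^n$.

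\medskip
{\it A differential inequality.} Fix $(q,a)$ and consider the curves with $d(\sigma(0),q)<\ell$. These stay in $B_{2\ell}(q)$. Put $F=f_a$, $G=f_{a+\tau}$ and
$$
\xi\equiv(1-t)\dot\sigma+\nabla F(\sigma)\, ,\qquad E\equiv1+\delta^{-2}\big(|\xi|^2+K(\sigma)\big)\, .
$$
In Euclidean space $\xi$ vanishes exactly when $\sigma$ is on course to reach $q$ at time $1$. Since $|\xi|^2=(1-t)^2c^2+2(1-t)dF(\dot\sigma)+|\nabla F|^2$, we can differentiate it by (\ref{e:chain}), and the derivative is $2S_a(\xi,\dot\sigma)$. As $S_a(\nabla F,\cdot)=-\frac12dw_a$, this means that
\begin{align}\label{e:xi}
(1-t)\frac{d}{dt}|\xi|^2=2S_a(\xi,\xi)+\langle\nabla w_a,\xi\rangle\, .
\end{align}
Next, $K=F-G+n\tau+\kappa\int_a^{a+\tau}f_r\,dr$ by (\ref{e:k}). Therefore
\begin{align}\label{e:K}
(1-t)\frac{d}{dt}K(\sigma)&\leq\langle\nabla F-\nabla G,\xi-\nabla F\rangle+C\delta^2\notag\\
&\leq\tfrac12|\xi|^2+\tfrac12\big(|\nabla G|^2-|\nabla F|^2\big)+C\delta^2\, .
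\end{align}
We have $|\nabla G|^2-|\nabla F|^2=2(G-F)-w_{a+\tau}+w_a$. Here $G-F\leq C\delta^2$ because $K\geq0$, and $-w_{a+\tau}\leq C\delta^2\mu_{a+\tau}$ because $\psi_{a+\tau}\geq0$, and $w_a\leq2\psi_a+C\delta^2$ because $\mu_a\geq0$. Thus (\ref{e:xi}) and (\ref{e:K}) give
\begin{align}\label{e:Gronwall}
\frac{d}{dt}\log E\leq C_0\big(1+b(\sigma)\big)\, ,\qquad C_0=C_0(n,v_0,D)\, .
\end{align}

\medskip
{\it Most targets are kept.} Let $\Lambda=7e^{2C_0}$. A target of $\dot\sigma(0)$ has $E(0)\leq6$. Call it {\it lost} if
$$
\int_0^{1/2}b(\sigma)\,1_{\{E\leq\Lambda\}}\,dt>1\, ,
$$
and {\it kept} otherwise. For almost every kept target, (\ref{e:Gronwall}) shows that $E$ never reaches $\Lambda$, so that $|\xi|\leq C\delta$ on $[0,\frac12]$.

The key point is that for given $(q,a)$, $t$ and $x=\sigma(t)$, the condition $E\leq\Lambda$ forces $K(x)\leq\Lambda\delta^2$ and confines $\dot\sigma(t)$ to a ball of radius $C\delta$ in $T_x$. The bound on the distribution of $\dot\sigma(t)$ and (\ref{e:b}) therefore show that the triples $(\sigma,q,a)$ with $(q,a)$ lost have measure at most
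$$
CL\delta^n\int_Y\int\!\int_{B_{2\ell}(q)\cap\{K\leq\Lambda\delta^2\}}b\,dx\,d\bar a\,dq\leq CL\delta^n\cE\, .
$$
Comparing with the first step, the factors $\delta^n$ cancel. Outside a set of $\tilde\pi$-measure at most $CL\cE$, every curve has a set of kept targets of positive measure.

For such a target,
$$
F(\sigma(\tfrac12))-F(\sigma(0))=\int_0^{1/2}\big(\langle\xi,\dot\sigma\rangle-(1-t)c^2\big)\,dt=-\tfrac38c^2+O(\delta)\, .
$$
Also $|F-f|\leq C\delta$, and $|d(\sigma(0),q)-c|<\delta$ by (\ref{e:target}). Hence $d(\sigma(\frac12),q)^2=\frac14c^2+O(\delta)$, and so $d(\sigma(0),\sigma(\frac12))\geq c/2-C\delta/\ell$. We have shown that
$$
\tilde\pi\big\{d(\sigma(0),\sigma(\tfrac12))<c/2-C\delta/\ell\big\}\leq CL\cE\, .
$$
Letting $\delta\to0$ proves (\ref{e:goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wellposed}]
Let $\pi$ be a regular family on $I$, and let $I'$ be a compact interval in the interior of $I$. Apply Proposition \ref{p:minimizing} to each of the $O(\ell^{-1})$ intervals $[m\ell/16,m\ell/16+\ell/8]$, $m\in\mathbb Z$, which meet $I'$. The curves which fail to minimize on one of them have measure $O(\ell^{-n-1}\cE)$, which tends to zero with $\ell$. Hence
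\begin{itemize}
\item[$(*)$] almost every curve of a regular family is a locally minimizing unit speed geodesic in the interior of its interval.
\end{itemize}

Regular families are produced by the superposition principle \cite[Theorem 7.1]{AT}. It states the following. Suppose a weakly continuous curve of probability measures on $\RR^\NN$, defined on a compact interval, solves the continuity equation of a Borel vector field whose components are integrable with respect to it. Then it is the curve of marginals of a measure on the integral curves of that field. Our coordinates are bounded and polynomials are $C^1$-dense on cubes. So on any compact interval, every nonnegative bounded solution of (\ref{e:Liouville}) is the curve of densities of a regular family.

We claim that $\rho\equiv1$ is a solution, that is, $\int\cX Q\,d\cL=0$. Take $Q=c(x)\,du_1(v)\cdots du_k(v)$, where the $u_m$ are eigenfunctions and $c$ is a product of eigenfunctions. If $k$ is even then $\cX Q$ is odd in $v$. If $k$ is odd, the average of $\cX Q$ over a unit sphere is a constant times the sum of the complete contractions of $\nabla(c\,du_1\otimes\cdots\otimes du_k)$. The contraction which pairs the derivative with the $m$-th slot equals $\langle\nabla\tilde c,\nabla u_m\rangle+\tilde c\,{\rm tr}\Hess u_m$, where $\tilde c\in W^{1,2}$ is $c$ times a product of terms $\langle\nabla u_p,\nabla u_{p'}\rangle$. Its integral vanishes since ${\rm tr}\Hess u_m=\Delta u_m$. This proves the claim. Thus there is a regular family on $[0,1]$ all of whose marginals are $\cL$. Gluing translates of it along their common marginals gives such a family $\pi_0$ on $\RR$.

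Now let $\pi,\pi'$ be regular families on $[0,T]$ with the same initial distribution $\nu\leq L\cL$. Choose $v$ according to $\nu$. Given $v$, choose independently a past according to $\pi_0$ and two futures according to $\pi$ and $\pi'$, each conditioned on $\dot\sigma(0)=v$. Joining the past to either future gives a regular family on $(-\infty,T]$. By $(*)$ the two joined curves are almost surely locally minimizing. They have the same past, so by (e) they coincide.

Taking $\pi=\pi'=\pi_0$, and also reversing time, we see that $\pi_0$ conditioned on $\dot\sigma(0)=v$ is a single curve $\gamma_v$. Put $\Phi_tv=\dot\gamma_v(t)$. For each $t$ this is an almost everywhere defined map of $SY$ which preserves $\cL$, and the first statement holds by $(*)$. The second follows by taking for $\pi'$ the family $\pi_0$ weighted by $\frac{d\nu}{d\cL}(\dot\sigma(0))$. Applied to the time translates of $\pi_0$, it gives $\Phi_{s+t}=\Phi_s\circ\Phi_t$ almost everywhere. For the third, add a constant to make $\rho$ nonnegative and represent it by a regular family. The second statement then says that $\rho_t\cL$ is the image of $\rho_0\cL$ under $\Phi_t$.
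\end{proof}

\section{Proof of Theorems 1.2 and 1.3}

In this section we fix a sequence $Y_\alpha\to Y$ in $\cM$, possibly constant, and numbers $h_\alpha\to0$. No relation between the two is assumed. We study operators on $L^2(Y_\alpha)$ at frequency $h_\alpha^{-1}$. We usually suppress the index $\alpha$, and all limits are as $\alpha\to\infty$. Constants may now depend on the finitely many eigenfunction indices under discussion, but not on $\alpha$.

We use the standard stability theory for pointed measured convergence of ${\rm RCD}(K,n)$ spaces, see \cite{ChC2}, \cite{GMS}, \cite{AH1}, \cite{AH2}, \cite{AHT}. Heat kernels converge strongly in $L^2$. The heat flow at a positive time takes $L^2$-strongly convergent sequences to $W^{1,2}$-strongly convergent ones. Locally uniformly convergent functions with uniformly bounded gradients and Laplacians converge strongly in $W^{1,2}_{loc}$, and their Laplacians converge weakly. Finally, eigenvalues converge, and after passing to a subsequence each $\varphi_j^\alpha$ converges uniformly and in $W^{1,2}$, with bounded Lipschitz constant, to the member $\varphi_j$ of an eigenbasis of $Y$. In particular, with
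$$
\Gamma_{jk}\equiv\langle\nabla\varphi_j,\nabla\varphi_k\rangle\, ,
$$
the joint distribution of the functions $\varphi_j,\Gamma_{jk}$ on $Y_\alpha$ converges to that on $Y$. Passing to subsequences is harmless, since the limits in the two theorems do not depend on the eigenbasis.

Our first task is to find a substitute for the calculus of symbols. Put
\begin{align}
H\equiv-h^2\Delta\, ,\qquad R\equiv e^{-H}\, ,\qquad V_j\equiv-ih\langle\nabla\varphi_j,\nabla\,\cdot\,\rangle\, ,\qquad\Tr_h\equiv(2\pi h)^n\Tr\, ,
\end{align}
and let $\|A\|_1=\Tr_h|A|$, $\|A\|_2^2=\Tr_hA^*A$. The operator norm is written $\|A\|$. We call $\varphi_j$, $R$, $V_jR$ and $(V_jR)^*$ the {\it generators}. Each is bounded uniformly in $\alpha$. We assign to $\varphi_j$ the function $\varphi_j(x)$ on $TY$, to $R$ the function $e^{-|v|^2}$, and to both of the others the function $d\varphi_j(v)e^{-|v|^2}$. Extending multiplicatively and linearly assigns a bounded function $[W]$ to each formal linear combination $W$ of words in the generators. Let $\cW$ be the span of the words which contain $RR$.

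\begin{lemma}\label{l:Weyl}
For $W\in\cW$ we have $\Tr_hW\to\int_{TY}[W]\,dx\,dv$.
\end{lemma}
\begin{proof}
By cyclicity of the trace we may assume $W=RW'R$ for a word $W'$. Then
$$
\Tr_hW=\int_{Y_\alpha}\theta(x)\,dx\, ,\qquad\theta(x)=(2\pi h)^n\big\langle W'p_{h^2}(x,\cdot),p_{h^2}(x,\cdot)\big\rangle\, ,
$$
and $|\theta|\leq C$. The Gaussian integral $\int_{T_x}[W]\,dv$ is a fixed polynomial $\Theta(x)$ in the $\varphi_j(x)$ and $\Gamma_{jk}(x)$. This polynomial also makes sense on $Y_\alpha$, and its integrals converge. So it is enough to show that $\theta-\Theta\to0$ in measure on $Y_\alpha$.

For fixed $r$, the two functions
\begin{align}\label{e:good_points}
\frac{\Vol(B_{rh}(x))}{\omega_n(rh)^n}-1\, ,\qquad h^{-n}\int_{B_{rh}(x)}|\Gamma_{jk}-\Gamma_{jk}(x)|
\end{align}
tend to zero in measure. For the first, use volume convergence at a small fixed radius, followed by Bishop-Gromov. For the second, use the Poincar\'e inequality and the fact that $\Gamma_{jk}$ is bounded in $W^{1,2}$. By a diagonal argument there are sets $U_\alpha$ with $\Vol(Y_\alpha\setminus U_\alpha)\to0$ on which the functions (\ref{e:good_points}) tend to zero uniformly, for all $r,j,k\in\NN$.

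Let $x_\alpha\in U_\alpha$. By volume rigidity \cite{DG}, the spaces $(Y_\alpha,h^{-1}d,h^{-n}\Vol,x_\alpha)$ converge to $\RR^n$. On them the functions $h^{-1}(\varphi_j-\varphi_j(x_\alpha))$ have bounded gradients, and Laplacians of size $O(h)$. Along a subsequence they converge in $W^{1,2}_{loc}$ to Lipschitz harmonic functions, that is, to linear functions $\langle e_j,\cdot\rangle$. By (\ref{e:good_points}) we have $\langle e_j,e_k\rangle=\lim\Gamma_{jk}(x_\alpha)$. We may also assume that $\varphi_j(x_\alpha)\to c_j$.

It follows that $\varphi_j$, $R$ and $V_jR$ take $L^2$-strongly convergent sequences on the rescaled spaces to such sequences. They act on the limits as the Fourier multipliers $c_j$, $e^{-|v|^2}$ and $\langle e_j,v\rangle e^{-|v|^2}$. The same holds for $(V_jR)^*=R(V_j-ih\Delta\varphi_j)$, first for $W^{1,2}$-strongly convergent sequences and then in general by its uniform boundedness. Applying $W'$ to the rescaled heat kernels and using Plancherel's theorem, we get $\theta(x_\alpha)-\Theta(x_\alpha)\to0$. As $x_\alpha\in U_\alpha$ was arbitrary, this proves the lemma.
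\end{proof}

\begin{definition}
A uniformly bounded sequence of operators $A$ on $L^2(Y_\alpha)$ has {\it symbol} $a\in L^2\cap L^\infty(TY)$, written $A\sim a$, if for every $\epsilon>0$ there is $W\in\cW$ with $\limsup\|A-W\|_2+\|a-[W]\|_{L^2}<\epsilon$.
\end{definition}

This relation is linear, respects adjoints, and is preserved by multiplication by a generator. If $A\sim a$ and $A'\sim a'$, then
\begin{align}\label{e:calculus}
AA'\sim aa'\, ,\qquad\Tr_hAA'\to\int aa'\, ,\qquad\|A-A'\|_2\to\|a-a'\|_{L^2}\, .
\end{align}
For the first, approximate $A'$ by $W'$ and then $A$ by $W$, and use $\|AA'-WW'\|_2\leq\|A\|\,\|A'-W'\|_2+\|A-W\|_2\|W'\|$. The other two follow from Lemma \ref{l:Weyl}. Polynomials in the $\varphi_j$ are dense in $C(Y)$. So multiplying $A$ by a uniformly convergent sequence of continuous functions multiplies its symbol by their limit.

Applied to the powers of $R$, the lemma says that the measures $(2\pi h)^n\sum_jr_j^2\delta_{r_j}$, where $r_j=e^{-h^2\lambda_j^2}$, converge weakly on $[0,1]$ to an absolutely continuous measure. Polynomial approximation then gives $\chi(H)\sim\chi(|v|^2)$ for every bounded, piecewise continuous $\chi$ of compact support. In particular
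$$
\Pi\equiv1_{[0,1]}(H)\sim1_\cB\, ,\qquad\cB\equiv\{|v|\leq1\}\subseteq TY\, ,
$$
and $V_j\Pi=(V_jR)(e^H\Pi)\sim d\varphi_j(v)1_\cB$.

We will first treat the Schr\"odinger evolution
\begin{align}
A^t\equiv e^{itH/2h}Ae^{-itH/2h}\, ,\qquad\frac{d}{dt}A^t=\cD A^t\, ,\qquad\cD A\equiv\frac{i}{2h}(HA-AH)\, ,
\end{align}
for operators on the finite dimensional range of $\Pi$. Let
$$
M_j\equiv\Pi\varphi_j\Pi\, ,\qquad\dot M_j\equiv\cD M_j=\Pi\big(V_j-\tfrac{ih}{2}\Delta\varphi_j\big)\Pi\, .
$$
From now on a {\it polynomial} $Q$ is a real polynomial in $\varphi_j$, $d\varphi_j(v)$ and $|v|^2$, and we put $\cX|v|^2=0$. By Stone-Weierstrass, polynomials are dense in $L^p(\cB)$ for $p<\infty$. We obtain an operator $\hat Q$ by substituting $M_j$, $\dot M_j$ and $H\Pi$ for the variables in some fixed order, and $\Pi$ for $1$. Then $\hat Q\sim Q1_\cB$.

The one delicate term in $\cD\hat Q$ is $\cD\dot M_j$, which involves $\Hess\varphi_j$. If this tensor oscillated at the scale of the wavelength, it could scatter waves. The next lemma excludes this. Its proof uses the truncation argument of Boccardo and Murat \cite{BM}.

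\begin{lemma}\label{l:Hessian}
For every $j$ and $\epsilon>0$ there is a finite sum $Z=\sum c_{kl}\,d\varphi_k\otimes d\varphi_l$, whose coefficients are fixed polynomials in the eigenfunctions, such that $\int|\Hess\varphi_j-Z|<\epsilon$ on $Y$ and on $Y_\alpha$ for all large $\alpha$.
\end{lemma}
\begin{proof}
Such sums are dense among the $L^1$ tensors on $Y$. So it suffices to show that $\int|\Hess\varphi_j-Z|$ converges to its value on $Y$ for each $Z$.

For $u=\varphi_k\pm\varphi_l$ the Bochner inequality gives $\Delta|\nabla u|^2\geq-C$. Testing with $\|\eta\|_\infty\pm\eta$ and polarizing, we see that $\Gamma=\Gamma_{kl}$ satisfies $|\int\langle\nabla\Gamma,\nabla\eta\rangle|\leq C\|\eta\|_\infty$ for all $\eta\in W^{1,2}\cap L^\infty$. The same then holds for $z=\Gamma-P_s\Gamma$, uniformly in $s$. Taking for $\eta$ the truncation of $z$ at the levels $\pm r$ gives $\int_{\{|z|<r\}}|\nabla z|^2\leq Cr$. We also have $\|\nabla z\|_{L^2}\leq C$ and $\|z\|_{L^2}\leq C\sqrt s$. With $r=s^{1/3}$ this yields
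\begin{align}\label{e:truncation}
\int|\nabla(\Gamma-P_s\Gamma)|\leq C\sqrt r+C\sqrt s/r\leq Cs^{1/6}\, .
\end{align}
For fixed $s$ the eigenfunction expansion of $P_s\Gamma$ converges in $W^{1,2}$ uniformly in $\alpha$, and each of its coefficients converges as $\alpha\to\infty$. So by (\ref{e:truncation}), each function $\Gamma_{m;kl}\equiv\langle\nabla\varphi_m,\nabla\Gamma_{kl}\rangle$ is approximated arbitrarily well in $L^1$, on $Y$ and on $Y_\alpha$ for large $\alpha$, by one linear combination of the $\Gamma_{mp}$. Hence the joint distribution of all the $\varphi_k$, $\Gamma_{kl}$ and $\Gamma_{m;kl}$ converges.

Now recall that
\begin{align}\label{e:Koszul}
2\Hess\varphi_j(\nabla\varphi_k,\nabla\varphi_l)=\Gamma_{k;jl}+\Gamma_{l;jk}-\Gamma_{j;kl}\, .
\end{align}
All the tangent spaces have dimension $n$. So wherever a given $n\times n$ principal minor of $(\Gamma_{kl})$ is nonzero, $|\Hess\varphi_j-Z|$ is a fixed continuous function of finitely many of these quantities. At almost every point of $Y$ some such minor is nonzero. Therefore $|\Hess\varphi_j-Z|$ converges in distribution. As it is bounded in $L^2$, its integral converges.
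\end{proof}

\begin{lemma}\label{l:commutator}
For every $j$ and $\epsilon>0$ there is a polynomial $Q$ with
\begin{align}
\limsup\|\cD\dot M_j-\hat Q\|_1+\int_\cB|\Hess\varphi_j(v,v)-Q|<\epsilon\, .
\end{align}
\end{lemma}
\begin{proof}
For a $2$-tensor $Z$ on $Y_\alpha$, let $\Op Z$ be the operator on the range of $\Pi$ given by $\langle(\Op Z)u,u'\rangle=h^2\int Z(\nabla u,\nabla\bar u')$. The heat kernel bounds give, almost everywhere,
$$
\sum_{h\lambda_k\leq1}|\nabla\varphi_k|^2(x)\leq e^2\int|\nabla_xp_{h^2}(x,y)|^2\,dy\leq Ch^{-n-2}\, .
$$
The sum on the left is the same for every orthonormal basis of the range of $\Pi$. Applying Cauchy-Schwarz to a singular value decomposition, we get
\begin{align}\label{e:Op}
\|\Op Z\|_1\leq C\int|Z|\, .
\end{align}

Let $I=\int\varphi_j\varphi_k\varphi_l$. Integration by parts gives $\int\Gamma_{j;kl}=\frac12\lambda_j^2(\lambda_k^2+\lambda_l^2-\lambda_j^2)I$, so by (\ref{e:Koszul})
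$$
\int\Hess\varphi_j(\nabla\varphi_k,\nabla\varphi_l)=\tfrac14\big(\lambda_j^4-(\lambda_k^2-\lambda_l^2)^2\big)I\, .
$$
The $(k,l)$ entry of $\cD^2M_j$ is $-\frac14h^2(\lambda_k^2-\lambda_l^2)^2I$. This proves the virial identity
\begin{align}\label{e:virial}
\cD\dot M_j=\Op(\Hess\varphi_j)-\tfrac14h^2\lambda_j^4M_j\, ,
\end{align}
in which the last term tends to zero in $\|\cdot\|_1$.

Take $Z$ from Lemma \ref{l:Hessian} and let $Q=Z(v,v)$. Then $\Op Z=\sum(V_l\Pi)^*c_{kl}V_k\Pi\sim Q1_\cB$, and so $\|\Op Z-\hat Q\|_1\leq\|\Pi\|_2\|\Op Z-\hat Q\|_2\to0$. The lemma now follows from (\ref{e:Op}) and (\ref{e:virial}).
\end{proof}

We extend the flow to $TY$ by $\Phi_t(sv)=s\Phi_{st}v$ for $s>0$ and $|v|=1$. It preserves $dx\,dv$. We can now bring in Theorem \ref{t:wellposed}.

\begin{proposition}\label{p:Schrodinger}
If $0\leq A\leq\Pi$ and $A\sim a$, then $A^t\sim a\circ\Phi_t$ for every $t$.
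\end{proposition}
\begin{proof}
For each polynomial $Q$ we have
\begin{align}\label{e:Heisenberg}
\frac{d}{dt}\Tr_h(A^t\hat Q)=-\Tr_h(A^t\,\cD\hat Q)\, .
\end{align}
Since $\cD$ is a derivation, Lemma \ref{l:commutator} shows that $\|\cD\hat Q\|_1$ is bounded. So along a subsequence $\Tr_h(A^t\hat Q)$ converges for all $Q$, locally uniformly in $t$. By (\ref{e:calculus}) the limit is bounded by $C\|Q\|_{L^2(\cB)}$. It therefore equals $\int_\cB\rho_tQ$ for a weakly continuous curve $\rho_t\in L^2(\cB)$ with $\rho_0=a$. By (\ref{e:calculus}) again, $\hat Q$ may be replaced here by any operator with the same symbol. Passing to the limit in
$$
0\leq\Tr_h(A^t\hat Q^*\hat Q)\leq\Tr_h(\hat Q^*\hat Q)
$$
gives $0\leq\int_\cB\rho_tQ^2\leq\int_\cB Q^2$. As polynomials are dense in $L^4(\cB)$, we get $0\leq\rho_t\leq1$.

Expand $\cD\hat Q$ by the Leibniz rule, using $\cD M_j=\dot M_j$ and $\cD(H\Pi)=0$, and replace each $\cD\dot M_j$ by its approximation from Lemma \ref{l:commutator}. Because $\|A^t\|\leq1$ and $|\rho_t|\leq1$, errors in $\|\cdot\|_1$ and in $L^1(\cB)$ are harmless, and we find that $\Tr_h(A^t\cD\hat Q)\to\int_\cB\rho_t\cX Q$. So (\ref{e:Heisenberg}) becomes
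\begin{align}\label{e:limit_equation}
\int_\cB\rho_tQ=\int_\cB aQ-\int_0^t\!\int_\cB\rho_r\,\cX Q\,dr\, .
\end{align}
We may multiply $Q$ by any polynomial in $|v|^2$. Hence for almost every $s\in(0,1)$ the identity (\ref{e:limit_equation}) holds on the sphere bundle $\{|v|=s\}$, for all $Q$ and almost every $t$. The operator $\cX$ raises the degree in $v$ by one. Thus $(t,v)\mapsto\rho_{-t/s}(sv)$, made weakly continuous by a change on a null set of times, is a bounded solution of (\ref{e:Liouville}) with initial value $a(sv)$. By Theorem \ref{t:wellposed}.3 we get $\rho_t=a\circ\Phi_t$ for almost every $t$, and then for all $t$ by continuity. In particular the limit does not depend on the subsequence.

Finally, $\|A^t\|_2=\|A\|_2\to\|a\|_{L^2}=\|a\circ\Phi_t\|_{L^2}$. Expanding the square gives $\|A^t-\hat Q\|_2\to\|a\circ\Phi_t-Q\|_{L^2(\cB)}$, which is as small as we like for a suitable $Q$.
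\end{proof}

On a narrow band of frequencies the wave group and the Schr\"odinger group act in nearly the same way, up to a change of time. This gives the following.

\begin{proposition}\label{p:wave}
Let $a_\alpha:Y_\alpha\to[0,1]$ be $1$-Lipschitz functions converging uniformly to $a$, and let $t_\alpha\to t$. Then $a_\alpha(t_\alpha)\Pi\sim a(\gamma_{v/|v|}(t))1_\cB$.
\end{proposition}
\begin{proof}
Fix $s_0\in(0,1)$ and divide $(s_0,1]$ into intervals $J=(s_J,s_J+\eta]$. Let $\Pi_J=1_J(\sqrt H)$ and $A_J=\Pi_Ja_\alpha\Pi_J$. Then $a_\alpha\Pi-\sum A_J$ has symbol $a1_{\{|v|\leq s_0\}}$, so its norm $\|\cdot\|_2$ is eventually at most $Cs_0^{n/2}$. Conjugation by the wave group preserves this norm and fixes $\Pi$.

The wave group at time $t_\alpha$ multiplies the $(k,l)$ entry of $A_J$ by $e^{it_\alpha(\lambda_k-\lambda_l)}$. The Schr\"odinger group at time $t/s_J$ multiplies it by $e^{ith(\lambda_k^2-\lambda_l^2)/2s_J}$. For $h\lambda_k,h\lambda_l\in J$ these factors differ by at most $|\lambda_k-\lambda_l|(|t_\alpha-t|+|t|\eta/s_0)$, while
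$$
s_0|\lambda_k-\lambda_l|\,|(A_J)_{kl}|\leq|(\cD A_J)_{kl}|\, .
$$
For $u$ in the range of $\Pi_J$ we have $|\langle(\cD A_J)u,u\rangle|\leq h\int|u||\nabla a_\alpha||\nabla u|\leq\|u\|_{L^2}^2$. So $\sum_J\|\cD A_J\|_2^2\leq\|\Pi\|_2^2\leq C$. As the blocks are orthogonal,
$$
\limsup\Big\|a_\alpha(t_\alpha)\Pi-\sum_JA_J^{t/s_J}\Big\|_2\leq Cs_0^{n/2}+C|t|\eta s_0^{-2}\, .
$$
By Proposition \ref{p:Schrodinger} the sum has symbol $\sum_Ja(\gamma_{v/|v|}(t|v|/s_J))1_J(|v|)$. On $\{s_0<|v|\leq1\}$ this differs from $a(\gamma_{v/|v|}(t))$ by at most $|t|\eta/s_0$. Let $\eta\to0$ and then $s_0\to0$.
\end{proof}

We can now finish the proofs.

\begin{proof}[Proof of Theorem \ref{t:Egorov}]
Suppose the theorem fails for some $k,T,\epsilon$, along spaces $Y_\alpha$, functions $a_m^\alpha$, times $t_m^\alpha$ and frequencies $h_\alpha^{-1}\to\infty$. By compactness we may assume that $Y_\alpha\to Y$ in $\cM$, that $a^\alpha_m\to a_m$ uniformly and that $t^\alpha_m\to t_m$. Write $\mathcal Q_\alpha(\lambda)$ and $\mathcal C_\alpha$ for the first and second terms of (\ref{e:Egorov}) on $Y_\alpha$, and $\mathcal C$ for the second term on $Y$.

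By Proposition \ref{p:wave} the operators $a^\alpha_m(t^\alpha_m)\Pi$ and $\Pi a^\alpha_m(t^\alpha_m)\Pi$ have the same symbol, so their difference tends to zero in $\|\cdot\|_2$. We may therefore insert $\Pi$ between the factors below, and (\ref{e:calculus}) gives
\begin{align}\label{e:sequence}
\mathcal Q_\alpha(h_\alpha^{-1})=\frac{\Tr_h\big(\Pi\,a^\alpha_1(t^\alpha_1)\cdots a^\alpha_k(t^\alpha_k)\,\Pi\big)}{\Tr_h\Pi}\to\mathcal C\, .
\end{align}
The proof of (\ref{e:sequence}) applies to every convergent sequence of data and every $h_\alpha\to0$. Applied to a constant sequence, it shows that $\mathcal Q_\alpha(\lambda)\to\mathcal C_\alpha$ as $\lambda\to\infty$ for each fixed $\alpha$. Choose $\lambda'_\alpha\geq\alpha$ with $|\mathcal Q_\alpha(\lambda'_\alpha)-\mathcal C_\alpha|<1/\alpha$. Applied with $h_\alpha=1/\lambda'_\alpha$, it shows that $\mathcal C_\alpha\to\mathcal C$. So for the original frequencies $\mathcal Q_\alpha(h_\alpha^{-1})-\mathcal C_\alpha\to0$, which is a contradiction.
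\end{proof}

\begin{proof}[Proof of Theorem \ref{t:QE}]
With (\ref{e:sequence}) in hand the argument is the classical one of \cite{Sh}, \cite{Z}, \cite{CdV}. We begin with the second statement. By uniform approximation and an affine change, we may assume that the $a_\alpha$ are $1$-Lipschitz with values in $[0,1]$. Let $A_T=\frac1T\int_0^Ta_\alpha(t)\,dt-\bar a$. For a normalized eigenfunction $\varphi$ we have
$$
\Big|\int a_\alpha|\varphi|^2-\bar a\Big|^2=|\langle A_T\varphi,\varphi\rangle|^2\leq\langle A_T^2\varphi,\varphi\rangle\, .
$$
By (\ref{e:sequence}) with $k=1,2$ and dominated convergence, the upper limit of the expression in (\ref{e:variance}) is at most
\begin{align}\label{e:time_average}
\int_{SY}\Big|\frac1T\int_0^Ta(\gamma_v(t))\,dt-\bar a\Big|^2d\cL(v)\, .
\end{align}
By the mean ergodic theorem this tends to zero as $T\to\infty$.

For the first statement take $Y_\alpha=Y$. By (\ref{e:variance}), for each $a\in C(Y)$ we have $\int a|\varphi_j|^2\to\bar a$ along a set of indices of density one. A diagonal argument over a countable dense set of functions gives a single such set which serves for all $a$.
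\end{proof}

\begin{proof}[Proof of Corollary \ref{c:convex}]
Let $Y$ be the double of $\Omega$. The odd extensions of a Dirichlet eigenbasis and the even extensions of a Neumann eigenbasis, once normalized, together form an eigenbasis of $Y$. By Weyl's law each of the two families has density $\frac12$ in it. If $a\in C(Y)$ is even, its time averages are functions on the phase space of the billiard, so (\ref{e:time_average}) tends to zero as $T\to\infty$. Thus (\ref{e:variance}) holds for even $a$, and hence it holds for each of the two families separately. We conclude as before.
\end{proof}

\begin{thebibliography}{AFFGP}
\small

\bibitem[AFFGP]{AFFGP} L. Ambrosio, A. Figalli, G. Friesecke, J. Giannoulis and T. Paul, {\it Semiclassical limit of quantum dynamics with rough potentials and well-posedness of transport equations with measure initial data}, Comm. Pure Appl. Math. 64 (2011).

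\bibitem[AH1]{AH1} L. Ambrosio and S. Honda, {\it New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.

\bibitem[AH2]{AH2} L. Ambrosio and S. Honda, {\it Local spectral convergence in ${\rm RCD}^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem[AHT]{AHT} L. Ambrosio, S. Honda and D. Tewodrose, {\it Short-time behavior of the heat kernel and Weyl's law on ${\rm RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem[AT]{AT} L. Ambrosio and D. Trevisan, {\it Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

\bibitem[BM]{BM} L. Boccardo and F. Murat, {\it Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations}, Nonlinear Anal. 19 (1992).

\bibitem[BMS]{BMS} E. Bru\`e, A. Mondino and D. Semola, {\it The metric measure boundary of spaces with Ricci curvature bounded below}, Geom. Funct. Anal. 33 (2023); arXiv:2205.10609.

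\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, {\it Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

\bibitem[Ch]{Ch} J. Cheeger, {\it Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[ChC1]{ChC1} J. Cheeger and T. H. Colding, {\it Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[ChC2]{ChC2} J. Cheeger and T. H. Colding, {\it On the structure of spaces with Ricci curvature bounded below I, III}, J. Differential Geom. 46 (1997) and 54 (2000).

\bibitem[CN1]{CN1} T. H. Colding and A. Naber, {\it Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem[CN2]{CN2} T. H. Colding and A. Naber, {\it Lower Ricci curvature, branching, and bi-Lipschitz structure of uniform Reifenberg spaces}, Adv. Math. 249 (2013); arXiv:1111.2184.

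\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, {\it Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. 102 (1985).

\bibitem[De]{De} Q. Deng, {\it H\"older continuity of tangent cones in ${\rm RCD}(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem[DG]{DG} G. De Philippis and N. Gigli, {\it Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[DL]{DL} R. DiPerna and P.-L. Lions, {\it Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem[FLP]{FLP} A. Figalli, M. Ligab\`o and T. Paul, {\it Semiclassical limit for mixed states with singular and rough potentials}, Indiana Univ. Math. J. 61 (2012).

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, {\it Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

\bibitem[G1]{G1} N. Gigli, {\it On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).

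\bibitem[G2]{G2} N. Gigli, {\it Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem[GMS]{GMS} N. Gigli, A. Mondino and G. Savar\'e, {\it Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem[GP]{GP} N. Gigli and E. Pasqualetto, {\it Equivalence of two different notions of tangent bundle on rectifiable metric measure spaces}, Comm. Anal. Geom. 30 (2022).

\bibitem[Ha]{Ha} B.-X. Han, {\it Ricci tensor on ${\rm RCD}^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).

\bibitem[Ho]{Ho} S. Honda, {\it A weakly second-order differential structure on rectifiable metric measure spaces}, Geom. Topol. 18 (2014).

\bibitem[JLZ]{JLZ} R. Jiang, H. Li and H. Zhang, {\it Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem[KLP]{KLP} V. Kapovitch, A. Lytchak and A. Petrunin, {\it Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021).

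\bibitem[MN]{MN} A. Mondino and A. Naber, {\it Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem[O]{O} OpenAI, {\it Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces}, preprint (2026), github.com/openai/math.

\bibitem[P]{P} A. Petrunin, {\it Alexandrov meets Lott-Villani-Sturm}, M\"unster J. Math. 4 (2011).

\bibitem[Sa]{Sa} G. Savar\'e, {\it Self-improvement of the Bakry-\'Emery condition and Wasserstein contraction of the heat flow in ${\rm RCD}(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem[Sh]{Sh} A. Shnirelman, {\it Ergodic properties of eigenfunctions}, Uspekhi Mat. Nauk 29 (1974).

\bibitem[Z]{Z} S. Zelditch, {\it Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987).

\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, {\it Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).

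\end{thebibliography}

\end{document}
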